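# The small boundary property and the topology of the set of ergodic measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kerr, Kopsacheilis and Petrakos proved that a minimal action has the small boundary property if its set of ergodic measures is compact and finite-dimensional. We show that for amenable groups σ-compactness alone suffices, with no assumption of finite dimension, freeness or a Rokhlin property. For arbitrary groups, σ-compactness together with property C suffices. We also show that neither hypothesis of the original theorem can simply be deleted. In particular, there is a minimal homeomorphism without the small boundary property whose ergodic measures form a zero-dimensional space.

## 1. Introduction

Let a countable group $G$ act continuously on a compact metrizable space $X$. Write $M_G(X)$ for the simplex of invariant Borel probability measures and $\mathcal E$ for its set of extreme points, the ergodic measures. The space $\mathcal E$ is Polish in the weak\* topology, and $M_G(X)$ is *Bauer* if $\mathcal E$ is compact. The action has the *small boundary property* (SBP) if $X$ has a basis of open sets whose boundaries are null for every $\mu\in M_G(X)$.

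### Previous results

The SBP is elementary when $\mathcal E$ is countable. Beyond this, the best results known to me that deduce it from the topology of $\mathcal E$ are the following.

* **Kerr–Kopsacheilis–Petrakos [KKP].** A minimal action of a countably infinite group has the SBP if $\mathcal E$ is compact and finite-dimensional. This extends a theorem of Ma [Ma].
* **Elliott–Niu [EN1]** (see also the introduction of [KKP]). A free minimal action of an amenable group has the SBP if $\mathcal E$ is compact and the action has the *uniform Rokhlin property*.

The uniform Rokhlin property holds for free minimal $\mathbb Z^d$-actions. Whether it holds for all free minimal actions of amenable groups is recorded as open in [SR], and it is still imposed as a hypothesis in [EN2, Section 1].

### New results

A space has *property C* if, for every sequence $(\mathcal U_n)$ of open covers, there are families $\mathcal V_n$ of pairwise disjoint open sets such that each member of $\mathcal V_n$ lies in a member of $\mathcal U_n$ and $\bigcup_n\mathcal V_n$ is a cover. Every metrizable space that is a countable union of finite-dimensional subspaces has property C [AG].

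**Theorem A.** *Suppose that $G\curvearrowright X$ is minimal and $\mathcal E$ is σ-compact. Then the action has the SBP in each of the following cases:*

*(a) $G$ is amenable;*

*(b) $G$ is arbitrary and every compact subset of $\mathcal E$ has property C.*

*In (a), minimality can be replaced by the existence of an infinite minimal factor. In (b), it can be replaced by the absence of finite orbits.*

Part (b) weakens both hypotheses on $\mathcal E$ in [KKP]. Part (a) removes the uniform Rokhlin property and freeness from the Elliott–Niu theorem, and weakens compactness. In particular, **every minimal action of an amenable group with a Bauer simplex of invariant measures has the SBP**.

The next two theorems show that neither hypothesis of [KKP] suffices alone.

**Theorem B.** *Every infinite residually finite group with property (T), for example $\mathrm{SL}_3(\mathbb Z)$, has a free minimal action without the SBP for which $\mathcal E$ is compact.*

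**Theorem C.** *There is a free minimal $\mathbb Z$-action without the SBP for which $\mathcal E$ is zero-dimensional.*

It follows that Theorem A(a) is optimal in the following sense.

**Corollary D.** *Let $\mathcal C$ be a class of Polish spaces that is closed under homeomorphism and under passing to closed subspaces. Then every minimal action of a countable amenable group with $\mathcal E\in\mathcal C$ has the SBP if and only if every member of $\mathcal C$ is σ-compact.*

*Proof.* One direction is Theorem A(a). Conversely, a Polish space that is not σ-compact contains a closed copy of $\mathbb N^{\mathbb N}$, and hence of every zero-dimensional Polish space [Kec, Theorems 7.10 and 7.8]. So if $\mathcal C$ has such a member, it contains the space $\mathcal E$ of Theorem C. ∎

We also remove the dimension hypothesis from the corollaries in [KKP].

**Corollary E.** *A minimal action of a countably infinite amenable group with σ-compact $\mathcal E$ has mean dimension zero. If it is free, it is almost finite exactly when it has comparison. If it is free and $G$ is finitely generated of polynomial growth, then $C(X)\rtimes G$ is $\mathcal Z$-stable.*

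*Proof.* The SBP implies mean dimension zero [LW, Theorem 5.4]. For free actions, almost finiteness is equivalent to the SBP together with comparison [KS]. Minimal actions of groups of polynomial growth have comparison [N], and free minimal almost finite actions have $\mathcal Z$-stable crossed products [Ker]. ∎

### Method and credits

Section 2 reduces the SBP to a continuous selection problem. It uses a Baire category formulation of the SBP going back to Lindenstrauss [L] (see also [EN1]), and a gluing step analogous to Ozawa's description of the centre of a tracial completion [O].

For amenable groups we solve the selection problem without towers. A general position argument produces a function all of whose level sets are small. Petridis's lemma on product sets [P] then makes its sublevel sets almost invariant.

The argument for property C is modelled on Uspenskij's selection theorem [U]. Conditions of σ-compactness and countable dimension on trace simplices of C\*-algebras appear in [Lin]. In both counterexamples, minimality is arranged by the Toeplitz-type device of [LW].

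**Notation.** Functions are real-valued, $\|\cdot\|$ is the supremum norm, and $P(X)$ is the space of Borel probability measures on $X$. We write $\mu(h)=\int h\,d\mu$ and $\mu(f=t)=\mu(f^{-1}(t))$. For $t\in\mathbb R$ we put
$$\langle t\rangle=\min\{1,\max\{0,t\}\}.$$

## 2. Reduction to a selection problem

Let $\chi_k(t)=\langle 1-k|t|\rangle$. Since $\mu(f=0)=\inf_k\mu(\chi_k\circ f)$,
$$(f,\mu)\mapsto\mu(f=0)\ \text{ is upper semicontinuous on } C(X)\times P(X).\tag{2.1}$$

Fix a symmetric probability measure $q$ on $G$ with full support and $q(e)\ge1/2$. Define continuous maps $\pi_n:X\to P(X)$ and operators $A_n$ by
$$\pi_n(x)=\sum_g q^{*n}(g)\,\delta_{gx},\qquad A_nh(x)=\sum_g q^{*n}(g)\,h(gx).$$

**Lemma 2.1.** *If $K\subseteq\mathcal E$ is compact and $h\in C(X)$, then $\sup_{\mu\in K}\|A_nh-\mu(h)\|_{L^2(\mu)}\to0$.*

*Proof.* On $L^2(\mu)$, the operator $A_1$ is self-adjoint with spectrum in $[0,1]$, and $A_n=A_1^n$. Its fixed vectors are $G$-invariant by strict convexity, hence constant. By the spectral theorem, $\|A_nh-\mu(h)\|_{L^2(\mu)}$ decreases to $0$. It is continuous in $\mu$, so Dini's theorem applies. ∎

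Say that a compact set $K\subseteq\mathcal E$ has *property (S)* if, for all $f\in C(X)$ and $\rho,\varepsilon>0$, there is a norm-continuous map $K\to C(X)$, $\mu\mapsto f_\mu$, with
$$\|f_\mu-f\|\le\rho\quad\text{and}\quad\mu(f_\mu=0)<\varepsilon\qquad(\mu\in K).$$

**Proposition 2.2.** *If $\mathcal E$ is a countable union of compact sets with property (S), then the action has the SBP.*

*Proof.* Let $K$ have property (S). By (2.1) and compactness, the set
$$\mathcal O(K,\varepsilon)=\{f\in C(X):\mu(f=0)<\varepsilon\text{ for all }\mu\in K\}$$
is open. We show that it is dense.

Given $f$ and $\rho$, take $(f_\mu)$ as in (S). The open sets $\{\mu\in K:\mu(\chi_k\circ f_\mu)<\varepsilon\}$ increase with $k$ and cover $K$. So for some $k$ we have $\max_{\mu\in K}\mu(\chi_k\circ f_\mu)<\varepsilon$.

By Dugundji's theorem, extend $\mu\mapsto f_\mu$ to a continuous map from $P(X)$ into the closed $\rho$-ball about $f$. Put
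$$F_n(x)=f_{\pi_n(x)}(x).$$
Then $F_n\in C(X)$ and $\|F_n-f\|\le\rho$.

For $\eta>0$, the set of pairs $(\nu,\nu')$ with $\|f_\nu-f_{\nu'}\|\ge\eta$ is compact and misses the diagonal. Hence there are $h_1,\dots,h_m\in C(X)$ with
$$\|f_\nu-f_{\nu'}\|\le\eta+\sum_i|\nu(h_i)-\nu'(h_i)|\qquad(\nu,\nu'\in P(X)).$$
Thus $|F_n-f_\mu|\le\eta+\sum_i|A_nh_i-\mu(h_i)|$ pointwise. By Lemma 2.1, $\sup_{\mu\in K}\|F_n-f_\mu\|_{L^1(\mu)}\to0$. Since
$$\mu(F_n=0)\le\mu(\chi_k\circ F_n)\le\mu(\chi_k\circ f_\mu)+k\|F_n-f_\mu\|_{L^1(\mu)},$$
we have $F_n\in\mathcal O(K,\varepsilon)$ for large $n$. This proves density.

By Baire's theorem, there is a dense set of $f\in C(X)$ with $\mu(f=0)=0$ for all $\mu\in\mathcal E$. By ergodic decomposition, the same holds for all $\mu\in M_G(X)$. Given an open set $U$ and $x\in U$, choose such an $f$ with $f(x)>0$ and $f<0$ on $X\setminus U$. Then $\{f>0\}$ is an open neighbourhood of $x$ inside $U$ whose boundary lies in $\{f=0\}$. ∎

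## 3. Amenable groups

### A function with small level sets

For a finite set $L$ and a finite set $P\subseteq[0,1]^L$, let $V(P)$ be the set of nonzero numbers that occur as coordinates of elements of $P$.

**Lemma 3.1.** *There is a continuous $\Phi:[0,1]^L\to\mathbb R$ such that $|P|\le|V(P)|+1$ for every finite set $P$ on which $\Phi$ is constant.*

*Proof.* Fix $n\ge1$ and linear maps $\lambda_0,\dots,\lambda_{n+1}:\mathbb R^n\to\mathbb R^L$, each coordinate of which is either zero or a coordinate projection. Let $W\subseteq\mathbb R^n$ be the open set of those $t$ for which the $n+2$ points $\lambda_i(t)$ are distinct.

For compact $T\subseteq W\cap[0,1]^n$, consider the set of $\Phi\in C([0,1]^L)$ that are nonconstant on $\{\lambda_0(t),\dots,\lambda_{n+1}(t)\}$ for every $t\in T$. This set is open. We show that it is dense.

Let $\Phi_0$ be a polynomial, and let $\mathcal P$ be the space of polynomials on $\mathbb R^L$ of degree at most $n+1$. Elements of $\mathcal P$ take arbitrary values at any $n+2$ distinct points. Therefore
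$$W\times\mathcal P\to\mathbb R^{n+1},\qquad(t,p)\mapsto\big((\Phi_0+p)(\lambda_it)-(\Phi_0+p)(\lambda_0t)\big)_{i=1}^{n+1}$$
is a submersion. Its zero set is empty or a manifold of dimension $\dim\mathcal P-1$, so it projects to a Lebesgue-null subset of $\mathcal P$. Taking a small $p$ outside this null set proves density.

There are countably many choices of $n$ and $(\lambda_i)$, and each $W\cap[0,1]^n$ is σ-compact. By Baire's theorem, a single $\Phi$ is nonconstant on all these configurations. Finally, a set $P$ with $|P|\ge|V(P)|+2$ contains such a configuration, with $n=|V(P)|$ and $t$ an enumeration of $V(P)$. ∎

**Lemma 3.2.** *Suppose that $G$ is amenable and the action has an infinite minimal factor. For every $\delta>0$ there is $u\in C(X)$ with $\mu(u=t)<\delta$ for all $t\in\mathbb R$ and $\mu\in M_G(X)$.*

*Proof.* All invariant measures on the factor are atomless. The measure of a closed ball about a fixed point of the factor is an upper semicontinuous function of the measure, and it decreases to $0$ with the radius. By compactness the convergence is uniform over invariant measures. Pulling back a small open ball and using minimality, we obtain an open set $U\subseteq X$ and a finite set $L\subseteq G$ with
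$$X=\bigcup_{s\in L}s^{-1}U,\qquad \mu(U)<\delta/2\quad(\mu\in M_G(X)).$$

Choose $\phi\in C(X,[0,1])$ with $\{\phi>0\}=U$. Put $\Pi(x)=(\phi(sx))_{s\in L}$, which is never the zero vector. Let $u=\Phi\circ\Pi$, with $\Phi$ from Lemma 3.1.

Fix $t\in\mathbb R$, $x\in X$ and a finite set $D\subseteq G$. For $p\in\Phi^{-1}(t)$ and $a\in(0,1]$, let
$$m(p)=|\{g\in D:\Pi(gx)=p\}|,\qquad n(a)=|\{g\in LD:\phi(gx)=a\}|.$$
If $p_s=a$, the injection $g\mapsto sg$ shows that $m(p)\le n(a)$. So for $k\ge1$, the finite set $P_k=\{p\in\Phi^{-1}(t):m(p)\ge k\}$ satisfies $V(P_k)\subseteq\{a:n(a)\ge k\}$. If $P_k$ is nonempty then so is $V(P_k)$, and Lemma 3.1 gives
$$|P_k|\le2|V(P_k)|\le2\,|\{a:n(a)\ge k\}|.$$
Summing over $k\geq 1$ yields
$$|\{g\in D:u(gx)=t\}|\le2\,|\{g\in LD:gx\in U\}|.$$
Integrating in $x$, we get $|D|\,\mu(u=t)\le2|LD|\,\mu(U)$. Letting $D$ run through a Følner sequence gives $\mu(u=t)\le2\mu(U)<\delta$. ∎

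### Making all sublevel sets almost invariant

The first part of the next proof is Petridis's argument [P].

**Lemma 3.3.** *Let $G$ be amenable, $E\subseteq G$ finite and $\eta>0$. There is a nonempty finite set $F\subseteq G$ such that*
$$\mu(gFB\,\triangle\,FB)\le2\eta$$
*for all $g\in E$, all Borel sets $B\subseteq X$ and all $\mu\in M_G(X)$.*

*Proof.* Assume $e\in E$. Choose a nonempty finite $F$ of least cardinality with $|EF|\le(1+\eta)|F|$. By this choice,
$$|EF\setminus EF'|\le(1+\eta)|F\setminus F'|\qquad\text{for all }F'\subseteq F.$$
Let $C\subseteq G$ be finite, let $c\in G$, and put $F'=\{s\in F:sc\in FC\}$. Adjoining $c$ to $C$ adds exactly $|F\setminus F'|$ elements to $FC$, and at most $|EF\setminus EF'|$ elements to $EFC$. By induction,
$$|EFC|\le(1+\eta)|FC|\qquad\text{for all finite }C\subseteq G.$$

Given $x\in X$ and a finite set $D\subseteq G$, apply this to $C=\{g\in(EF)^{-1}D:gx\in B\}$. We obtain
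$$|\{g\in D:gx\in EFB\}|\le|EFC|\le(1+\eta)\,|\{g\in F(EF)^{-1}D:gx\in FB\}|.$$
Integrating and letting $D$ run through a Følner sequence gives $\mu(EFB)\le(1+\eta)\mu(FB)$. Hence $\mu(gFB\,\triangle\,FB)=2\mu(gFB\setminus FB)\le2\eta$ for $g\in E$. ∎

### Proof of Theorem A(a)

The SBP is trivial when $X$ is finite, so assume that the action has an infinite minimal factor. By Proposition 2.2, it suffices to verify (S) for each compact $K\subseteq\mathcal E$. Let $f,\rho,\varepsilon$ be given. Fix an integer $N>10/\varepsilon$ and put $\eta=N^{-2}$.

**Step 1: almost invariant sets are almost independent of $f$.** For $1\le i\le N$ let
$$I_i=\Big[\frac{i-1}N,\frac iN\Big],\qquad h_i(x)=\big\langle1-2N\operatorname{dist}(f(x)/\rho,\,I_i)\big\rangle .$$
Then $h_i=1$ on $\{f/\rho\in I_i\}$, and $\sum_ih_i\le2$. By Lemma 2.1, choose $n$ with $\|A_nh_i-\mu(h_i)\|_{L^2(\mu)}\le\eta$ for all $i$ and all $\mu\in K$. Choose a finite set $E\subseteq G$ with $q^{*n}(E)\ge1-\eta$.

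Suppose that $\mu\in K$ and that a Borel set $S$ satisfies $\mu(gS\triangle S)\le4\eta$ for all $g\in E$. Then
$$\int_SA_nh_i\,d\mu=\sum_gq^{*n}(g)\int_{gS}h_i\,d\mu$$
differs from $\int_Sh_i\,d\mu$ by at most $5\eta$. Consequently
$$\int_Sh_i\,d\mu\le\mu(S)\mu(h_i)+6\eta.\tag{3.1}$$

**Step 2: construction of $f_\mu$.** Take $F$ from Lemma 3.3 for $E$ and $\eta$. Then take $u$ from Lemma 3.2 for $\delta=1/(N|F|)$. Put
$$v(x)=\min_{s\in F}u(s^{-1}x).$$
For all $t\in\mathbb R$ and $\mu\in K$,
$$\{v\le t\}=F\{u\le t\},\qquad\{v<t\}=F\{u<t\},\qquad\mu(v=t)<1/N.\tag{3.2}$$

There is $r>0$ with $\mu(|v-t|\le r)\le1/N$ for all $t$ and all $\mu\in K$. Otherwise, compactness and the portmanteau theorem would produce $t$ and $\mu\in K$ with $\mu(v=t)\ge1/N$. Define a smoothed distribution function by
$$H_\mu(t)=\int\Big\langle\frac{t-v(x)}r\Big\rangle\,d\mu(x).$$
It is nondecreasing, $r^{-1}$-Lipschitz and $[0,1]$-valued, and
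$$\mu(v\le t)-1/N\le H_\mu(t)\le\mu(v<t).\tag{3.3}$$
Set $f_\mu=f-\rho\,H_\mu\circ v$. Then $\|f_\mu-f\|\le\rho$. The map $\mu\mapsto f_\mu$ is norm-continuous, because $H_\mu(t)$ is continuous in $\mu$ and uniformly Lipschitz in $t$.

**Step 3: the zero set.** Fix $\mu\in K$ and let $S_i=\{H_\mu\circ v\in I_i\}$. If $S_i$ is nonempty, then $S_i=\{v\le b\}\setminus\{v<a\}$ for some $a\le b$ with $H_\mu(a),H_\mu(b)\in I_i$. By (3.3), $\mu(S_i)\le2/N$. By (3.2) and the choice of $F$, we have $\mu(gS_i\triangle S_i)\le4\eta$ for $g\in E$.

If $f_\mu(x)=0$, then for some $i$ we have both $x\in S_i$ and $h_i(x)=1$. So (3.1) gives
$$\mu(f_\mu=0)\le\sum_{i=1}^N\int_{S_i}h_i\,d\mu\le\frac2N\sum_i\mu(h_i)+6N\eta\le\frac{10}N<\varepsilon.\qquad∎$$

## 4. Arbitrary groups

**Lemma 4.1.** *Let $\mu\in P(X)$ be atomless, $L\subseteq C(X)$ compact and $\rho,\varepsilon>0$. There is $h\in C(X)$ with $\|h\|\le\rho$ and $\mu(f+h=0)<\varepsilon$ for all $f\in L$.*

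*Proof.* Take an integer $N>2/\varepsilon$. By equicontinuity, $X$ has a finite Borel partition such that every $f\in L$ oscillates by less than $\rho/N$ on each member $P$. Split each $P$ into $N$ Borel sets of equal measure. Choose compact subsets $C_{P,1},\dots,C_{P,N}$ of these so that $\mu(\bigcup_{P,i}C_{P,i})>1-\varepsilon/2$.

By Tietze's theorem there is $h\in C(X,[0,\rho])$ with $h=i\rho/N$ on $C_{P,i}$. For each $f\in L$ and each $P$, the zero set of $f+h$ meets at most one $C_{P,i}$. Its measure is therefore at most $1/N+\varepsilon/2<\varepsilon$. ∎

### Proof of Theorem A(b)

We may assume that there are no finite orbits, so all invariant measures are atomless. We verify (S) for a compact $K\subseteq\mathcal E$ with property C. Let $f,\rho,\varepsilon$ be given, and put $L_0=\{f\}$ and $r_0=\rho$.

Suppose that a compact set $L_{n-1}\subseteq C(X)$ and $r_{n-1}>0$ have been chosen. Apply Lemma 4.1 at each point of $K$. By (2.1) and the compactness of $L_{n-1}$ and $K$, we obtain a finite open cover $\mathcal U_n$ of $K$, functions $h_{n,U}$ for $U\in\mathcal U_n$ with $\|h_{n,U}\|\le r_{n-1}/2$, and a number $0<r_n\le r_{n-1}/2$ such that
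$$\mu(f'+h_{n,U}+f''=0)<\varepsilon\qquad(\mu\in U,\ f'\in L_{n-1},\ \|f''\|\le r_n).\tag{4.1}$$
Continue with the compact set $L_n=\{f'+th_{n,U}:f'\in L_{n-1},\ t\in[0,1],\ U\in\mathcal U_n\}$.

By property C and compactness, there are finite families $\mathcal V_1,\dots,\mathcal V_m$, each consisting of pairwise disjoint open sets, which together cover $K$ and such that each $V\in\mathcal V_n$ lies in some $U(n,V)\in\mathcal U_n$. Shrinking this cover, choose $\theta_{n,V}\in C(K,[0,1])$ vanishing outside $V$ so that at every point of $K$ some $\theta_{n,V}$ equals $1$. Put
$$f_\mu=f+\sum_{n=1}^m\sum_{V\in\mathcal V_n}\theta_{n,V}(\mu)\,h_{n,U(n,V)}.$$
This is continuous in $\mu$. Each inner sum has at most one nonzero term, so $\|f_\mu-f\|\le\sum_nr_{n-1}/2\le\rho$.

Given $\mu$, choose $n$ and $V$ with $\theta_{n,V}(\mu)=1$. The sum of $f$ and the terms of index less than $n$ lies in $L_{n-1}$. The terms of index greater than $n$ have total norm at most $r_n$. So (4.1) gives $\mu(f_\mu=0)<\varepsilon$. Proposition 2.2 completes the proof. ∎

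## 5. Compactness alone does not suffice

Both counterexamples use the following observation.

**Lemma 5.1.** *Let $X$ be a closed invariant subset of a compact metric $G$-space $\Omega$, and let $C_0,C_1\subseteq\Omega$ be disjoint nonempty closed sets. If $X$ has the SBP, there is $f\in C(\Omega)$ with $f<0$ on $C_0$, $f>0$ on $C_1$, and $\mu(f=0)=0$ for all $\mu\in M_G(X)$.*

*Proof.* By compactness there is an open subset $V$ of $X$ with $C_1\cap X\subseteq V$ and $\overline V\cap C_0=\emptyset$, whose boundary in $X$ is null for all invariant measures. Put
$$f=\operatorname{dist}\big(\cdot,(X\setminus V)\cup C_0\big)-\operatorname{dist}\big(\cdot,\overline V\cup C_1\big).$$
This function has the required signs, and its zero set in $X$ is the boundary of $V$. ∎

We also use an elementary fact. Let $y\in[0,1]$ and $a\in\mathbb R$, with $a<0$ if $y=0$ and $a>0$ if $y=1$. Then
$$y=\langle y-a\rangle\quad\Longrightarrow\quad a=0.\tag{5.1}$$

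### Proof of Theorem B

Glasner and Weiss [GW] proved that $\mathcal E$ is compact for every action of a property (T) group on a compact metrizable space. So it suffices to construct a free minimal action without the SBP for any countably infinite residually finite group $G$.

**The system.** Choose decreasing finite-index normal subgroups $G_n$ with trivial intersection. Then $G$ acts freely and minimally by left translation on the Cantor group $Z=\varprojlim G/G_n$. Let $G$ act on $\Omega=Z\times[0,1]^G$ by $g(\xi,y)=(g\xi,gy)$, where $(gy)(s)=y(sg)$. Fix finite sets $F_k\uparrow G$.

We construct clopen sets $\emptyset=O_0\subseteq O_1\subseteq\cdots$ in $Z$ and a locally constant function $\varphi:O=\bigcup_kO_k\to[0,1]$. At stage $k$, partition $Z$ into nonempty clopen sets $V$ of diameter less than $1/k$. Take them so small that, for $s\in F_k$, either $sV\cap O_{k-1}=\emptyset$, or $sV\subseteq O_{k-1}$ and $\varphi$ is constant on $sV$.

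For each $V$ and each $p\in\{0,\frac1k,\dots,1\}^{F_k}$, choose a nonempty clopen set $V_p\subseteq V$. We require that all the sets $sV_p$, with $s\in F_k$, be pairwise disjoint and have total Haar measure less than $2^{-k-1}$. Small neighbourhoods of points in distinct orbits will do. Form $O_k$ by adjoining to $O_{k-1}$ every $sV_p$ that is disjoint from it, and set $\varphi=p(s)$ on such a set. The Haar measure of $O$ is at most $1/2$.

Let
$$X=\{(\xi,y)\in\Omega:\ y(s)=\varphi(s\xi)\text{ whenever }s\xi\in O\}.$$
This set is nonempty, closed and invariant, and the action on it is free.

**Minimality.** Let $(\xi,y),(\xi',y')\in X$ and $k\ge1$. At stage $k$, take $V\ni\xi$ and $p$ with $|p-y|\le1/k$ on $F_k$. After translating $(\xi',y')$, we may assume $\xi'\in V_p$. For $s\in F_k$, we then have $y'(s)=y(s)$ if $sV\subseteq O_{k-1}$, and $y'(s)=p(s)$ otherwise. Letting $k\to\infty$ shows that $(\xi,y)$ lies in the orbit closure of $(\xi',y')$.

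**Failure of the SBP.** Suppose that $X$ has the SBP, and take $f$ from Lemma 5.1 for $C_i=\{y(e)=i\}$.

Given $k$, choose $n\ge k$ such that $O_k$ is a union of fibres of $Z\to H:=G/G_n$, on each of which $\varphi$ is constant. Pick $\xi_a$ in the fibre over $a\in H$. For $t\in[0,1]^H$, put $\omega_a(t)=(\xi_a,(t(sa))_{s\in G})$ and
$$\Psi(t)(a)=\begin{cases}\varphi(\xi_a)&\text{if }\xi_a\in O_k,\\ \langle t(a)-f(\omega_a(t))\rangle&\text{otherwise.}\end{cases}$$
By Brouwer's theorem, $\Psi$ has a fixed point $t$. By (5.1), the measure $\mu_k=|H|^{-1}\sum_a\delta_{\omega_a(t)}$ satisfies $\mu_k(f=0)\ge1/2$.

Let $\mu$ be a limit point of $(\mu_k)$. The points $g\omega_a(t)$ and $\omega_{ga}(t)$ have the same second coordinate, and their first coordinates have the same image in $G/G_n$. Hence $\mu$ is invariant. For each $l$, the closed set $\{(\xi,y):\xi\notin O_l\text{ or }y(e)=\varphi(\xi)\}$ has full $\mu_k$-measure for $k\ge l$, so it has full $\mu$-measure. By invariance, $\mu(X)=1$. But $\mu(f=0)\ge1/2$ by (2.1), a contradiction. ∎

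## 6. Dimension zero alone does not suffice

We now prove Theorem C. We decorate a $[0,1]$-valued sequence with signs that record how its block averages oscillate from one scale to the next. For an ergodic measure, the number of these signs that remain constant on very large blocks is a locally constant invariant. This makes $\mathcal E$ zero-dimensional. Doob's upcrossing inequality shows that the decoration constrains the sequence so little that a fixed point argument still rules out the SBP.

### 6.1. Words

The alphabet is the compact convex set
$$Q=\{(y,(z_{j,r})_{j,r\ge1}):\ 0\le y\le1,\ |z_{j,r}|\le y\}$$
with the product topology. We call $y$ *layer $0$* and $(z_{j,r})_r$ *layer $j$*. Fix a metric on $Q$ and use the maximum metric on its finite powers.

Let $\ell_0=1$. Given $\ell_k$, choose $d_k$ such that $Q^{\ell_k}$ is covered by $d_k$ sets of diameter at most $2^{-k}$. Put
$$m_k=2^{k+6}d_k,\qquad\ell_{k+1}=(d_k+m_k)\ell_k,\qquad\tau_k=2^{-k-5}.$$
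Thus $\tau_k=\sum_{i\ge k}d_i/m_i$.

A *$k$-block*, or block of *level* $k$, is an integer interval $[a\ell_k,(a+1)\ell_k)$. A $(k+1)$-block consists of $d_k+m_k$ blocks of level $k$. The first $d_k$ of these are *reserved*, and the other $m_k$ are its *children*. The *descendants* of a block are the block itself, its children, their children, and so on.

An *$n$-word* is an element of $Q^{\ell_n}$, indexed by $[0,\ell_n)$. Its *$k$-subwords* are its restrictions to $k$-blocks. The proportion of $k$-blocks in $[0,\ell_n)$ that are not descendants is at most $\tau_k$. The level-$0$ descendants form the set $D_n\subseteq[0,\ell_n)$ of *free sites*, and $|D_n|\ge\ell_n/2$.

For $h\in C(Q^{\ell_i})$ and an $n$-word $w$ with $n\ge i$, let $\bar h(w)$ be the average of $h$ over the subwords on the level-$i$ descendants. Taking $i=0$ defines $\bar y$ and $\bar z_{j,r}$. For $i\le k\le n$, the number $\bar h(w)$ is also the average of $\bar h$ over the level-$k$ descendants. Therefore
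$$\big|\bar h(w)-(\text{average of }\bar h\text{ over all }k\text{-subwords of }w)\big|\le2\|h\|\tau_k.\tag{6.1}$$

For each $i$, fix a countable dense subset of $C(Q^{\ell_i})$ consisting of functions that depend on finitely many layers. Arrange all these functions in a sequence $(h_j)_{j\ge1}$ in which each occurs infinitely often. By inserting zero functions, we may assume that $h_j\in C(Q^{\ell_{i_j}})$ with $i_j\le j$, and that $h_j$ depends only on the layers below $j$. Choose integers $R_j\ge3$ with
$$\frac{\|h_j\|+1}{R_j-2}\le2^{-j-2}.\tag{6.2}$$

For $0\le r<R_j$, let $\Sigma_{j,r}$ be the closed set of vectors $(\alpha,\beta,\zeta_1,\dots,\zeta_{R_j})$ satisfying
$$|\zeta_{r'}|=\alpha\ \ (1\le r'\le r),\qquad|\zeta_{r+1}|\le2^{-j},\qquad(-1)^r\beta\le2.$$
For fixed $j$, these sets are pairwise disjoint in the region $\alpha>2^{-j}$. Put $\Sigma_j=\{\alpha=0\}\cup\bigcup_r\Sigma_{j,r}$. A word $w$ of level at least $j$ is *$j$-bad* if
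$$\big(\bar y(w),\bar h_j(w),\bar z_{j,1}(w),\dots,\bar z_{j,R_j}(w)\big)\notin\Sigma_j.$$

An $n$-word is *$j$-admissible* if, for every free site, at most $R_j$ of the blocks of levels $j,\dots,n$ containing that site carry $j$-bad subwords. It is *admissible* if it is $j$-admissible for all $1\le j\le n$. Admissibility is a closed condition, and it passes to the subwords on children.

Define closed sets $Y_k\subseteq Q^{\ell_k}$ recursively, starting with $Y_0=Q$. Given $Y_k$, fix a list of $d_k$ elements of $Y_k$ that is $2^{-k}$-dense in $Y_k$. Let $Y_{k+1}$ consist of the admissible $(k+1)$-words whose reserved $k$-blocks carry this list and whose children carry words of $Y_k$.

Every element of $Q^{D_n}$ has a *completion* to an $n$-word, obtained by writing the fixed lists into the reserved blocks of all descendants. By induction, $Y_n$ is the set of admissible completions, and all $k$-subwords of its elements lie in $Y_k$. The completion $o_n$ of the zero assignment is admissible, so $Y_n\ne\emptyset$ and the recursion can continue. Note that $o_n$ is the only element of $Y_n$ with $\bar y=0$.

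### 6.2. The minimal system

Let $Z=\varprojlim\mathbb Z/\ell_k\mathbb Z$, and write $\xi_k\in[0,\ell_k)$ for the coordinates of $\xi\in Z$. On $\Omega=Z\times Q^{\mathbb Z}$ define
$$T(\xi,x)=(\xi+1,(x_{i+1})_i),\qquad W_k(\xi,x)=(x_{i-\xi_k})_{0\le i<\ell_k}.$$
Thus $W_k$ is the aligned $k$-word containing the origin. Put
$$X'=\{\omega\in\Omega:W_k(T^i\omega)\in Y_k\text{ for all }i,k\},\qquad X_0=\{(\xi,x)\in X':\xi\notin\mathbb Z\},\qquad X=\overline{X_0}.$$

The set $X'$ is closed and invariant. It is nonempty by compactness, using periodic repetitions of the words $o_n$. Every invariant measure on $X'$ projects to Haar measure on $Z$, so it is carried by $X_0$.

Let $\omega=(\xi,x)\in X_0$ and $\omega'\in X'$. Since $\omega'$ contains the $k$th list, some translate of $\omega'$ has the same coordinate $\xi_k$ as $\omega$ and has $W_k$ within $2^{-k}$ of $W_k(\omega)$. The intervals $[-\xi_k,\ell_k-\xi_k)$ exhaust $\mathbb Z$ because $\xi\notin\mathbb Z$. Hence $\omega$ lies in the orbit closure of $\omega'$. This shows that $(X,T)$ is minimal. It is free because it factors onto $Z$.

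### 6.3. The ergodic measures form a zero-dimensional space

For $\psi\in C(Q^{\ell_k})$ and $n\ge k$, the average of $\psi$ over all $k$-subwords of $W_n(\omega)$ is
$$\frac1{\ell_n}\sum_{-\xi_n\le i<\ell_n-\xi_n}\psi(W_k(T^i\omega)).\tag{6.3}$$
Its integral against an invariant measure $\mu$ is $\mu(\psi\circ W_k)$. If $\mu$ is ergodic, (6.3) converges almost everywhere to that number as $n\to\infty$, by Birkhoff's theorem for $T$ and $T^{-1}$.

Combining these facts with (6.1), we see that for every $h\in C(Q^{\ell_i})$ the limit
$$\hat h(\mu)=\lim_k\mu(\bar h\circ W_k)$$
exists, and $|\hat h(\mu)-\mu(\bar h\circ W_k)|\le2\|h\|\tau_k$ for $k\geq i$. So $\hat h$ is continuous on $M_{\mathbb Z}(X)$. Moreover, for ergodic $\mu$,
$$\bar h\circ W_n\to\hat h(\mu)\quad\text{almost everywhere.}\tag{6.4}$$

**Claim 1.** *The functions $\hat h$ separate invariant measures.*

Given $\psi\in C(Q^{\ell_i})$ and $k\ge i$, let $h\in C(Q^{\ell_k})$ be the average of $\psi$ over all $i$-subwords. Then $|\hat h(\mu)-\mu(\psi\circ W_i)|\le2\|\psi\|\tau_k$. So the numbers $\hat h(\mu)$ determine the law of every $W_i$. By invariance, $\xi_i$ is uniformly distributed and independent of $W_i$. The σ-algebras generated by $(\xi_i,W_i)$ increase and generate the Borel sets of $X_0$. This proves the claim.

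By compactness, the sets $\{\hat h<c\}$ therefore form a subbase for the topology of $M_{\mathbb Z}(X)$.

**Claim 2.** *At most one invariant measure has $\hat y(\mu)=0$.*

Let $h\in C(Q^{\ell_i})$ and $\varepsilon>0$. Since $o_i$ is the only zero of $\bar y$ on the compact set $Y_i$, there is $C$ with $|h-h(o_i)|\le\varepsilon+C\bar y$ on $Y_i$. Averaging gives $|\hat h(\mu)-h(o_i)|\le\varepsilon+C\hat y(\mu)$. Thus $\hat y(\mu)=0$ forces $\hat h(\mu)=h(o_i)$, and Claim 1 applies.

**Claim 3.** *For every ergodic $\mu$ and every $j$, the vector*
$$v_j(\mu)=\big(\hat y(\mu),\hat h_j(\mu),\hat z_{j,1}(\mu),\dots,\hat z_{j,R_j}(\mu)\big)$$
*lies in $\Sigma_j$.*

The events $\{\xi_n\in D_n\}$ decrease and have probability at least $1/2$. On their intersection, admissibility shows that at most $R_j$ of the words $W_k(\omega)$, $k\ge j$, are $j$-bad. Since $\Sigma_j$ is closed, the claim follows from (6.4).

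Now fix $N\ge1$ and consider the closed subset $\mathcal E_N=\{\mu\in\mathcal E:\hat y(\mu)\ge1/N\}$ of $\mathcal E$. If $2^{-j}<1/N$, Claim 3 partitions $\mathcal E_N$ into the finitely many relatively closed sets $\{v_j\in\Sigma_{j,r}\}$. Hence
$$U_j=\{\mu\in\mathcal E_N:v_j(\mu)\in\Sigma_{j,r}\text{ for some even }r\}$$
is clopen in $\mathcal E_N$, and
$$\mathcal E_N\cap\{\hat h_j<-2\}\subseteq U_j\subseteq\{\hat h_j\le2\}.$$

Suppose that $\mu\in\mathcal E_N$ and $\hat h(\mu)<c$. Choose $a>0$ and $b$ with $a\hat h(\mu)+b=-3$ and $ac+b=3$. Choose $j$ with $2^{-j}<1/N$ such that $h_j$ has the same domain as $h$ and $\|h_j-(ah+b)\|<1$. Then $\mu\in U_j\subseteq\{\hat h<c\}$.

It follows that each $\mathcal E_N$ is zero-dimensional. By Claim 2, $\mathcal E$ is the union of the closed sets $\mathcal E_N$ and at most one further point. A separable metrizable space that is a countable union of closed zero-dimensional sets is zero-dimensional [E, Theorem 1.3.1]. So $\mathcal E$ is zero-dimensional.

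### 6.4. Constructing admissible words

We write $y_i$ and $z_{j,r,i}$ for the coordinates of the letter at site $i$ of a word.

**Lemma 6.1.** *Let $1\le j\le n$. There are functions*
$$c^j_i:Q^{\ell_n}\to[0,1],\qquad s^j_{r,i}:Q^{\ell_n}\to\{-1,0,1\}\qquad(i\in D_n,\ 1\le r\le R_j)$$
*with the following properties.*

1. *Each $c^j_i$ is continuous, and $s^j_{r,i}$ is locally constant on $\{c^j_i>0\}$.*
2. *For every $w$, we have $c^j_i(w)=1$ for all but at most $2^{-j-1}|D_n|$ free sites $i$.*
3. *If $w$ satisfies $y_i\le c^j_i(w)$ and $z_{j,r,i}=s^j_{r,i}(w)\,y_i$ for all $i\in D_n$ and $r\le R_j$, then $w$ is $j$-admissible.*

*Proof.* Write $h=h_j$ and $R=R_j$, and omit the superscript $j$. Fix $w$. For a descendant $B$ of $[0,\ell_n)$, write $\bar y(B)$, $\bar h(B)$, and so on, for the values on $w|_B$.

*Thresholds.* Let $B$ be a descendant of level $k+1$, where $j\le k<n$. Let $B_1,\dots,B_m$ be its children, so $m=m_k$. For $t\in[0,m+1]$ put
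$$S(t)=\sum_{1\le a<t}\bar y(B_a),\qquad\gamma(t)=\frac t{m+1}+\sum_{a=1}^m\langle t-a+1\rangle\,\bar y(B_a).$$
The function $\gamma$ is jointly continuous in $t$ and $w$, and strictly increasing in $t$. Also $\gamma(0)=0$ and $0\le\gamma-S\le2$.

For $e\in\{0,1\}$, define $0\le q_e\le p_e\le m+1$ by
$$p_e=(m+1)\big\langle(-1)^e\bar h(B)-1\big\rangle,\qquad\gamma(q_e)=\tfrac12\gamma(p_e).$$
These numbers depend continuously on $w$, and
$$|2S(q_e)-S(p_e)|\le4.\tag{6.5}$$
Put $b(B_a)=\min\{1,\operatorname{dist}(a,\{p_0,p_1,q_0,q_1\})\}$. At most eight children of $B$ have $b(B_a)<1$.

*States and signs.* We assign a state in $\{0,\dots,R\}$ to every descendant of level at least $j$, from the top down. The block $[0,\ell_n)$ has state $0$. Let $B$ have level greater than $j$. If $B$ has state $R$, so do its children. If $B$ has state $r<R$, let $e=r\bmod2$ and apply the following rules.

* A child $B_a$ with $a<q_e$ receives state $r+1$, and we set $s_{r+1,i}=1$ at its free sites.
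* A child $B_a$ with $q_e\le a<p_e$ receives state $r+1$, and we set $s_{r+1,i}=-1$ at its free sites.
* A child $B_a$ with $a\ge p_e$ receives state $r$.

All signs not assigned in this way are $0$.

For $i\in D_n$, let $b_i$ be the minimum of $b$ over the blocks of levels $j,\dots,n-1$ containing $i$, with $b_i=1$ if $j=n$. Set $c_i=0$ if the $j$-block containing $i$ has state $R$, and $c_i=b_i$ otherwise.

*Proof of 1.* The function $b_i$ is continuous. Where $b_i>0$, none of the comparisons made for the blocks containing $i$ is a tie. So their states and the signs $s_{r,i}$ are locally constant there, and $c_i$ is continuous there. Continuity of $c_i$ elsewhere follows from $0\le c_i\le b_i$.

*Proof of 2.* Choose $i\in D_n$ uniformly at random. The probability that $b_i<1$ is at most $\sum_{k\ge j}8/m_k\le2^{-j-2}$.

The values of $\bar h$ on the blocks of levels $n,n-1,\dots,j$ containing $i$ form a martingale bounded by $\|h\|$. The state can advance from an even value only if $\bar h>1$ on the parent, and from an odd value only if $\bar h<-1$ on the parent. Reaching state $R$ therefore requires at least $(R-2)/2$ upcrossings of $[-1,1]$.

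By Doob's upcrossing inequality, the expected number of upcrossings is at most $(\|h\|+1)/2$. By Markov's inequality and (6.2), state $R$ is reached with probability at most $2^{-j-2}$. Adding the two bounds proves 2.

*Proof of 3.* Let $B$ be a descendant of level $k\ge j$. If $B$ has state $R$, then $y_i\le c_i=0$ at all its free sites. So $\bar y(B)=0$, and $B$ is not $j$-bad.

Suppose that $B$ has state $r<R$. For $1\le r'\le r$, the sign $s_{r',i}$ has the same value $\pm1$ at all free sites of $B$. Hence $|\bar z_{j,r'}(B)|=\bar y(B)$. We show by induction on $k$ that
$$|\bar z_{j,r+1}(B)|\le\sum_{j\le k'<k}\frac4{m_{k'}}\le2^{-j}.$$
For $k=j$ the left side is zero. For $k>j$, the children that advance contribute $(2S(q_e)-S(p_e))/m_{k-1}$ to the average, which is bounded by (6.5). The other children still have state $r$, so the induction hypothesis applies to them.

Thus $B$ can be $j$-bad only if $(-1)^r\bar h(B)>2$. In that case, if $k>j$, we have $p_e=m+1$ and all children of $B$ advance. The $j$-bad blocks containing a given free site therefore have distinct states in $\{0,\dots,R-1\}$, so there are at most $R$ of them. ∎

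### 6.5. Failure of the SBP

Suppose that $X$ has the SBP. Let $C_0$ and $C_1$ be the subsets of $\Omega$ on which the letter $x_0$ has $y=0$ and $y=1$, respectively. Take $f$ from Lemma 5.1.

Fix $n\ge1$. Let $Q_n\subseteq Q$ consist of the letters with $z_{j,r}=0$ unless $j\le n$ and $r\le R_j$. Then $Q_n^{D_n}$ is a finite-dimensional compact convex set. Identify its elements with their completions $w$. Let $\omega_w=(0,x)\in\Omega$, where $x$ is the periodic extension of $w$.

Define a self-map $w\mapsto w'$ of $Q_n^{D_n}$ by
$$y'_i=\min\big\{c^1_i(w),\dots,c^n_i(w),\ \langle y_i-f(T^i\omega_w)\rangle\big\},\qquad z'_{j,r,i}=s^j_{r,i}(w)\,y'_i.$$
It is continuous by Lemma 6.1(1), because $y'_i\le c^j_i(w)$. By Brouwer's theorem it has a fixed point $w$. By Lemma 6.1(3), $w$ is admissible, so $w\in Y_n$.

By Lemma 6.1(2), at least half of the free sites satisfy $c^1_i(w)=\dots=c^n_i(w)=1$. At each such site, (5.1) gives $f(T^i\omega_w)=0$. Hence
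$$\mu_n=\frac1{\ell_n}\sum_{0\le i<\ell_n}\delta_{T^i\omega_w}\qquad\text{satisfies}\qquad\mu_n(f=0)\ge\frac14.$$

Let $\mu$ be a limit point of $(\mu_n)$. It is invariant because $\ell_n\to\infty$. Each closed set $\{W_k\in Y_k\}$ has full $\mu_n$-measure for $n\ge k$, so it has full $\mu$-measure. Thus $\mu$ is carried by $X'$, and hence by $X$. But $\mu(f=0)\ge1/4$ by (2.1), contradicting the choice of $f$. This completes the proof of Theorem C. ∎
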